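\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newenvironment{proof}{\noindent{\it Proof.} }{\hfill$\Box$\medskip}

\title{Multiplicities in the Length Spectrum of the Billiard within an Ellipsoid in $\mathbb R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The length spectrum of the billiard within any ellipsoid in $\R^d$ with distinct semi-axes is shown to have bounded multiplicities. Outside an algebraic hypersurface in the space of caustics, the length of a closed trajectory, known only up to a rational factor, is proved to determine its caustics. For every non-circular ellipse, simplicity of the length spectrum and equality in the Poisson relation are obtained, with the exception of finitely many families of trajectories and their iterates.
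\end{abstract}

\section{Introduction}

We consider a particle which moves freely inside the ellipsoid
$$
\E:\ \frac{x_1^2}{a_1}+\dots+\frac{x_d^2}{a_d}=1,\qquad a_1>\dots>a_d>0,\quad d\ge2,
$$
and is reflected elastically from it. By a closed trajectory we mean a closed billiard polygon, possibly traversed several times. The lengths of these polygons form the {\it length spectrum}. The {\it multiplicity} of a length $L$ is the number of connected components of the set of closed trajectories of length $L$. Two lengths are {\it commensurable} if their ratio is rational.

Each trajectory has $d-1$ caustics $Q_{\alpha_1},\dots,Q_{\alpha_{d-1}}$ in the confocal family
$$
Q_\lambda:\ \frac{x_1^2}{a_1-\lambda}+\dots+\frac{x_d^2}{a_d-\lambda}=1.
$$
By the Poncelet theorem, closed trajectories come in families with common caustics and a common length. Periodicity is expressed by a relation on the Jacobian of a hyperelliptic curve. This description, on which we rely, is given in \cite{GrH} for the plane and by Dragovi\'c and Radnovi\'c \cite{DR98,DR04} for any $d$; in \cite{DR19} it takes the form of a polynomial Pell equation. It does not tell how many different families can have the same length.

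This question arises in spectral theory. A closed trajectory contributes a singularity to the wave trace at its length \cite{GM1}, and contributions of different families with the same length may cancel. For a generic domain, the lengths of distinct primitive trajectories are incommensurable \cite{PS}. That result is proved by perturbation and says nothing about a given integrable table. In a square, for instance, the multiplicities are unbounded.

For an ellipse, Guillemin and Melrose \cite{GM2} found simple lengths among trajectories which creep along the boundary. Hezari and Zelditch \cite{HZ} pointed out that the multiplicities are otherwise largely unknown, and named this as an obstacle in the inverse spectral problem. Koval \cite{Ko} studied coincidences of lengths near multiples of the perimeter, and excluded a countable set of eccentricities in order to avoid them. We know of no earlier result bounding the multiplicities of the whole length spectrum, even for $d=2$.

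The aim of this paper is to prove that {\it for every ellipsoid $\E$, in any dimension, the multiplicities of the length spectrum are bounded} (theorem 1). We also prove that, outside a hypersurface in the space of caustics, commensurable lengths occur only for equal caustics (theorem 2). For an ellipse, this leaves finitely many exceptional families.

The square of the mean chord length extends to a real-analytic function of complex caustic parameters. It is not holomorphic, but at periodic parameters it commutes with Galois conjugation. We study it by means of the relative Manin--Mumford theorem of Gao and Habegger \cite{GH} and the equidistribution theorem of Yuan and Zhang \cite{YZ}. Diophantine methods were brought to elliptical billiards by Corvaja and Zannier \cite{CZ}, for other finiteness questions. Our use of equidistribution is similar to that of Huguin \cite{Hu} for multipliers of rational maps. The main geometric step is proposition 1.

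\section{Length of a closed trajectory and Pell's equation}

Multiplicities have to be counted with degenerate caustics included. We therefore derive Pell's equation in a way which covers all trajectories and also gives the length. The tool is a known $2\times2$ form of the Moser--Veselov Lax representation \cite{MV,Jo}.

Put $e_i=1/a_i$ and $D=\mathrm{diag}(e_1,\dots,e_d)$. To a point $x$ and a unit vector $v$ we attach the columns $w_i=(x_i,v_i)^T$ and the matrix
$$
G(u)=\sum_{i=1}^d\frac{ue_i}{u-e_i}\,w_iw_i^T-\begin{pmatrix}1&0\\0&0\end{pmatrix}.
$$
The line $x+\R v$ touches $Q_\lambda$ exactly when $\det G(1/\lambda)=0$. The residues of $G$ have rank at most one, and $\det G=u+O(u^2)$ at $u=0$. If $x\in\E$ and $v$ points inwards, then
\begin{equation}\label{Ginf}
G(\infty)=\begin{pmatrix}0&c\\c&*\end{pmatrix},\qquad c=\langle Dx,v\rangle<0.
\end{equation}
Hence
$$
\det G=-c^2\,\frac{u(u-1/\alpha_1)\cdots(u-1/\alpha_{d-1})}{(u-e_1)\cdots(u-e_d)}.
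$$
The caustics are {\it non-degenerate} if the numbers $a_i$, $\alpha_j$ are all distinct.

One step of the motion is a flight of length $t>0$, followed by the reflection $v\mapsto v-\kappa Dx$, where $\kappa=2\langle Dx,v\rangle/|Dx|^2>0$ at the point of impact. It acts by
\begin{equation}\label{lax}
w_i\mapsto B(e_i)w_i,\quad G\mapsto BGB^T,\qquad
B(u)=\begin{pmatrix}1&0\\-\kappa u&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\end{equation}
For the flight this is clear. For the reflection it follows from $\langle Dx,x\rangle=1$, the value of $\kappa$, and the identity $e_i\frac{ue_i}{u-e_i}=u\frac{ue_i}{u-e_i}-ue_i$.

For a closed trajectory of length $L$ with $N$ reflections, put
$$
M=B_N\cdots B_1,\qquad p=\tfrac12\,\mathrm{tr}\,M,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$

\begin{definition}
The {\rm type} of a trajectory is the monic squarefree polynomial $f$ whose roots are the zeros and poles of odd order of $\det G$.
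\end{definition}

The type depends only on the caustics. It has degree $2d$ exactly when they are non-degenerate, and then it determines them.

\begin{lemma}\label{pell}
The polynomial $p$ has degree $N$ and satisfies
$$
p(0)=1,\qquad p'(0)=-L^2/2,\qquad p^2-fq^2=1
$$
for some polynomial $q$. If $\deg f=2g+2$, then at least $g+2$ roots of $f$, including $0$, belong to $\{0,e_1,\dots,e_d\}$.
\end{lemma}

\begin{proof}
The coefficient of $u^N$ in $2p$ is $\prod(-\kappa_kt_k)$, while $p(0)=1$ and $2p'(0)=-L\sum\kappa_k$. The quantity $\langle x,v\rangle$ increases by $t_k$ in a flight and decreases by $\kappa_k$ in a reflection. Thus $\sum\kappa_k=L$.

Since $MGM^T=G$ and $\det M=1$, the matrix $M$ commutes with the traceless matrix $GJ$. So $M=pI+\rho\,GJ$ with a rational function $\rho$, and $p^2-1=-\rho^2\det G$. This gives Pell's equation. Finally, if $\det G$ has $k$ poles, then they are simple and lie among the $e_i$. It also has $k$ zeros, so $2g+2\le 2k$.
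\end{proof}

\begin{lemma}\label{comp}
The closed trajectories with a given polynomial $p$ form a set whose number of connected components is bounded in terms of $d$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of pairs $(x,v)$, with $x\in\E$ and $v$ pointing inwards, for which $G$ is proportional over $\R(u)$ to a polynomial matrix $G_0$ with $\det G_0=-f$. Such a matrix has degree $g+1\le d$.

The given trajectories start in $\mathcal X$. Indeed, $M$ is the monodromy matrix of a periodic Jacobi operator, namely a string with masses $\kappa_k$ at distances $t_k$. Hence the roots of $p^2-1$ are at most double, and $M=\pm I$ at the double ones \cite{vM}. So $q$ divides $M-pI$, and $M=pI+qG_0J$.

Conversely, take $(x,v)\in\mathcal X$, and let $M_N$ be the product of the first $N$ matrices $B$ along its trajectory. By (\ref{Ginf}), near $u=\infty$ the matrix $GJ$ has a holomorphic basis of eigenvectors $\psi_\pm$, with eigenvalues tending to $\pm c$ and with $\psi_+(\infty)=(0,1)^T$. The number $c$ is conserved, since $\det G$ is. By (\ref{lax}), each step sends $\psi_\pm$ to multiples of the new $\psi_\pm$. The factor for $\psi_+$ is $-\kappa tu+O(1)$, and the factor for $\psi_-$ is of order $1/u$ because $\det B=1$.

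For one choice of the sign, the unimodular matrix $M_*=pI\pm qG_0J$ has eigenvalues of orders $u^{N}$, $u^{-N}$ on $\psi_+$, $\psi_-$. The polynomial matrix $M_NM_*^{-1}$ is then bounded, hence constant, and $(0,1)^T$ is its eigenvector. Its value at $u=0$ is upper triangular and unipotent. Therefore $M_N=M_*$.

If $w_i\ne0$, then $G_0(e_i)$ is a multiple of $w_iw_i^T$, so $M_N(e_i)w_i=p(e_i)w_i$. Thus the initial data of the given trajectories are exactly the points of $\mathcal X$ such that $w_i=0$ whenever $p(e_i)\ne1$. This set is semialgebraic, of complexity bounded in terms of $d$, and the assertion follows.
\end{proof}

\section{Torsion points in the space of caustics}

Let $T\subset\C$ be a set of $g+2$ points containing $0$. Denote by $S=S_T$ the variety of all $s=(u_1,\dots,u_g)\in\C^g$ with distinct coordinates outside $T$, and consider the curves
$$
\Gamma_s:\ y^2=f(u):=\prod_{e\in T}(u-e)\prod_{j=1}^g(u-u_j),
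$$
with points $\infty_\pm$ at infinity. Let $H=H^1(\Gamma_s)$ and $\hat H=H^1(\Gamma_s\setminus\{\infty_\pm\})$. The forms $Q\,du/y$ with $\deg Q\le g$ make up a subspace $F\subset\hat H_\C$, and those with $\deg Q<g$ make up $H^{1,0}$.

There is a unique monic polynomial $R$ of degree $g$ such that all periods of $\Omega=R\,du/y$ are purely imaginary. It depends real-analytically on the roots of $f$. We set
$$
b=\frac{[\Omega]}{2\pi i}\in\hat H_\R,\qquad \mu=-\frac{4R(0)^2}{f'(0)}.
$$
In a local flat frame, $b$ takes values in a fixed translate of $H_\R$. By the Riemann bilinear relations, $b$ modulo integral classes corresponds, up to sign, to the point $\xi=[\infty_+-\infty_-]$ of $\mathrm{Jac}\,\Gamma_s=H_\R/H_\Z$. In other words, $b$ is the {\it Betti map} of the section $\xi$ \cite{ACZ}. We call $s$ a {\it torsion point} if $\xi(s)$ has finite order, that is, if $b(s)$ is rational.

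\begin{lemma}\label{gal}
The type of a closed trajectory corresponds to a torsion point of $S_T$ for some $T\subset\{0,e_1,\dots,e_d\}$, and $\mu=(L/N)^2$ at that point. For any $T$, any torsion point $s\in S_T$ and any automorphism $\tau$ of $\C$, the point $\tau s\in S_{\tau T}$ is torsion and $\mu(\tau s)=\tau\mu(s)$.
\end{lemma}

\begin{proof}
If $Nb$ is integral, then $\exp(N\int_0\Omega)=p+qy$, where $p^2-fq^2=1$, $\deg p=N$ and $p(0)=1$. Conversely, such a solution gives $\Omega=p'\,du/(Nqy)$, for a suitable sign of $q$, and $Nb$ is integral. Since $2p'(0)=f'(0)q(0)^2$, we get
$$
\mu=-2p'(0)/N^2;
$$
when $q(0)=0$, both sides vanish. Both assertions follow from this formula and lemma \ref{pell}.
\end{proof}

For $v\in\C^g$ write $\partial_v=\sum v_j\,\partial/\partial u_j$, and let $\bar\partial_v$ be the conjugate operator. Forms are differentiated at fixed $u$, which differentiates their periods:
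\begin{equation}\label{var}
\partial_v\frac{Q\,du}{y}=\Bigl(\partial_vQ+\frac Q2\sum_j\frac{v_j}{u-u_j}\Bigr)\frac{du}y.
\end{equation}
Below, $X$ denotes either $S_T$ or a product $S_T\times S_{\tilde T}$. In the second case, $H$, $b$ and $\xi$ are taken componentwise. The next lemma is of a kind familiar from isoperiodic deformations; compare \cite{BG}.

\begin{lemma}\label{imm}
{\rm(a)} The class of {\rm(\ref{var})} in $\hat H_\C/F$ is the image of the vector $(v_jQ(u_j))_j$ under an injective linear map which depends only on $s$.

{\rm(b)} On any irreducible subvariety of $X$, the map $b$ is an immersion on a subset which is open and dense in the usual topology.
\end{lemma}

\begin{proof}
Suppose that a form $\bigl(Q_1+\sum c_j/(u-u_j)\bigr)du/y$, with $\deg Q_1\le g$, is exact. It has a primitive which is odd under the hyperelliptic involution, has at most simple poles at the points $(u_j,0)$, and is regular elsewhere. This primitive equals $yP/\prod(u-u_j)$ for a polynomial $P$. Since $y\sim\pm u^{g+1}$ at infinity, $P=0$. So the form vanishes, and (a) follows.

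If $b$ is constant along an arc in $S$, then the derivative of $\Omega$ along the arc is an exact form of this kind, hence zero. Thus $R^2/f$ is constant along the arc, and so is $f$. Therefore the fibres of $b$ contain no arcs. Since $b$ is real-analytic, they are discrete, and (b) follows from the constant rank theorem.
\end{proof}

We shall use the following theorem of Gao and Habegger \cite[theorem 1.1]{GH}. {\it Let $\mathcal B$ be an abelian scheme of relative dimension $n$ over a smooth irreducible quasi-projective complex variety. Let $Z\subset\mathcal B$ be an irreducible subvariety whose integer multiples have Zariski dense union in $\mathcal B$. If torsion points are Zariski dense in $Z$, then $\dim Z\ge n$.}

\begin{lemma}\label{lin}
Let torsion points be Zariski dense in an irreducible subvariety $Y\subset X$ of dimension $h$. Over a smooth Zariski open subset of $Y$ there is a rational variation of Hodge substructures $V\subset H$, of rank $2h$, such that $b$ locally takes values in a rational translate of $V_\R$. On a dense open set, $b$ is a local diffeomorphism to this translate. In particular, torsion points are dense in $Y$ in the usual topology.
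\end{lemma}

\begin{proof}
Take the identity component of the Zariski closure of $\Z\xi$ over the generic point of $Y$. It extends to an abelian subscheme $\mathcal B$ over an open subset. A multiple of $\xi$ is a section of $\mathcal B$ and generates a Zariski dense subgroup. Let $V$ be the first homology of the fibres of $\mathcal B$. Then $b$ locally takes values in a rational translate of $V_\R$. The rank of $V$ is at most $2h$ by the quoted theorem, and at least $2h$ by lemma \ref{imm}(b).
\end{proof}

Observe that $\bar\partial_v\Omega=(\bar\partial_vR)\,du/y$ is a holomorphic form. As $b$ is real, $\bar\partial_vb=0$ implies $\partial_vb=0$. Hence, for $Y\subset S$ as in lemma \ref{lin}, on a dense open subset of $Y$ we have
\begin{equation}\label{span}
V^{1,0}=\{\bar\partial_v\Omega:\ v\in T_sY\}.
\end{equation}

\begin{proposition}\label{nonconst}
Let $Y\subset S$ be an irreducible subvariety of positive dimension in which torsion points are Zariski dense. Then $\mu$ is not equal to a non-zero constant on $Y$.
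\end{proposition}

\begin{proof}
Take $h$ and $V$ from lemma \ref{lin}. We replace $Y$ by a Zariski open subset whenever necessary. Let $u_1,\dots,u_m$ be the coordinates which are not constant on $Y$, and put $k=g-m$. Write $f=A\Lambda$, where $\Lambda=\prod_{j\le m}(u-u_j)$. Then $A$ is a fixed squarefree polynomial of degree $m+2k+2$, and $A(0)=0$.

\smallskip
{\it Step 1: a distinguished form.} Let $\mathcal N$ be the space of holomorphic forms whose numerator is divisible by $\Lambda$. The derivatives of $\Omega$ along $Y$ are differentials of the second kind. Their poles are at most double and lie at the points $(u_j,0)$, $j\le m$, where every $\psi\in\mathcal N$ vanishes. By the residue formula, their cup products with $\psi$ are zero. These derivatives span $V_\C$ on a dense subset of $Y$, so $\mathcal N$ is orthogonal to $V_\C$ everywhere. Since $V$ is real,
\begin{equation}\label{orth}
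\int\eta\wedge\bar\psi=0\qquad(\eta\in V^{1,0},\ \psi\in\mathcal N).
\end{equation}
In particular, $\mathcal N\cap V^{1,0}=0$. Equality (\ref{orth}) holds for $\eta=\Omega$ too, by the Stokes theorem, because $\mathrm{Re}\int\Omega$ is single-valued with logarithmic singularities.

By lemma \ref{lin}, $\hat V=V_\C+\C[\Omega]$ is a local subsystem of $\hat H_\C$ of rank $2h+1$. It is an algebraic subbundle, since the Gauss--Manin connection has regular singularities \cite{De}. So is $U=\hat V\cap F=V^{1,0}\oplus\C\Omega$, which has rank $h+1$.

Choose $v\in T_sY$ with $v_1,\dots,v_m\ne0$. The linear map $U\to\hat V/U$ induced by $\partial_v$ has a non-zero kernel, by dimension. By lemma \ref{imm}(a), this kernel consists of the forms in $U$ with numerator divisible by $\Lambda$. It contains no non-zero holomorphic form. Hence it is spanned by a unique form
$$
\chi=\frac{W\Lambda\,du}{y}=W\sqrt{\Lambda/A}\,du,\qquad W\ \text{monic of degree}\ k.
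$$
The coefficients of $W$ are rational functions on $Y$.

\smallskip
{\it Step 2: $W$ does not depend on $s$.} The form $\psi=(u^k-W)\Lambda\,du/y$ belongs to $\mathcal N$, and $\chi\in U$. By (\ref{orth}), $\int(|\chi+\psi|^2-|\chi|^2)=\int|\psi|^2\ge0$. For monic polynomials $P$ of degree $n=m+2k$, consider the convergent area integral
$$
\mathcal I(P)=\int_\C\frac{|P|-|u|^n}{|A|}.
$$
We have just shown that $\mathcal I(W^2\Lambda)\le\mathcal I(u^{2k}\Lambda)$.

The integral $\|P_0\|=\int_\C|P_0/A|$ is a norm on polynomials of degree less than $n$. We have $\mathcal I(u^n+P_0)\le\|P_0\|$, and $\mathcal I(u^n+P_0)/\|P_0\|\to1$ as $\|P_0\|\to\infty$, by dominated convergence. Let $|P|_\infty$ be the largest modulus of a coefficient of $P$. It follows that $|W^2\Lambda|_\infty\le C|\Lambda|_\infty$ on $Y$. For polynomials of fixed degrees, $|W^2\Lambda|_\infty$ is comparable with $|W|_\infty^2|\Lambda|_\infty$. So the coefficients of $W$ are bounded rational functions on $Y$, hence constants.

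\smallskip
{\it Step 3: $Y$ is a product of curves.} For $v\in T_sY$, the form
$$
\eta_v=\partial_v\chi=\frac{W\,\partial_v\Lambda}{2y}\,du
$$
is holomorphic and belongs to $\hat V$. The map $v\mapsto\eta_v$ is injective, hence an isomorphism $T_sY\to V^{1,0}$.

Regard $T_sY$ as a subspace of the algebra $\C^m$ with coordinatewise multiplication. The numerator of $\eta_w$ takes the value $-\frac12w_jW(u_j)\Lambda'(u_j)$ at $u_j$, and we may assume $W(u_j)\ne0$. The classes of $\partial_v\eta_w$ lie in $\hat V$, and $\dim\hat V/U=h$. By lemma \ref{imm}(a), the products $vw$ with $v,w\in T_sY$ span a space of dimension at most $h$.

If $v\in T_sY$ is invertible, this span must be $v\,T_sY$. So $v^{-1}T_sY$ is a unital subalgebra of $\C^m$. It is therefore spanned by the indicator vectors of a partition of $\{1,\dots,m\}$ into $h$ blocks. On a Zariski open set the partition is the same, and the projection of $Y$ to the coordinates of each block has rank one. Thus $Y$ is dense in a product of curves $Y_1\times\dots\times Y_h$. Accordingly, $\Lambda=\Lambda_1\cdots\Lambda_h$.

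\smallskip
{\it Step 4: a degeneration.} From now on, suppose that $\mu$ is a non-zero constant on $Y$. Then $R(0)$ is holomorphic on $Y$, so $\bar\partial_vR(0)=0$. By (\ref{span}), the numerators of all $\eta_v$ vanish at $0$. The numerator of every form in $U$ is divisible by $W$, and $R(0)\ne0$, so $W(0)\ne0$. Hence $\Lambda(0)$ is a non-zero constant on $Y$.

Fix general points of $Y_2,\dots,Y_h$. On the smooth completion of $Y_1$ choose a point where one of the coordinates vanishes, with a local parameter $t$. Let $l\ge1$ be the largest order of vanishing of the $u_j(t)$, and let $\nu\ge1$ of them have this order. Put $\varepsilon=t^l$. Since $\Lambda=\Lambda(0)\prod(1-u/u_j)$, the substitution $u=\varepsilon z$ gives
\begin{equation}\label{resc}
\chi^2=\varepsilon\,a_t(z)\,\frac{dz^2}{z},\qquad a_t\to a\quad(t\to0).
\end{equation}
The convergence is locally uniform in $\C$, and $a$ is a polynomial of degree $\nu$ with $a(0)\ne0$. For any large fixed $\rho$ and all small $t$, the disc $|z|<\rho$ contains exactly $\nu+1$ branch points. Let $\Delta_t$ be its preimage on the curve.

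We claim that all periods of $\chi$ in $\Delta_t$ vanish. Order the $\nu+1$ branch points by a generic real linear function of $u$. For small $t$ in a narrow sector, the order does not change. The cycles lying over the segments between consecutive points generate $H_1(\Delta_t)$. Let $\gamma$ be one of them. By (\ref{resc}), the holomorphic function $\int_\gamma\chi$ is $O(|t|^{1/2})$ in the sector.

A basis of $V^{1,0}$ is formed by $\eta_1=t\,\partial_t\chi$ and by the derivatives $\eta_i=\varphi_i\chi$ along $Y_i$, $i\ge2$. Here the $\varphi_i$ are rational functions of $u$, independent of $t$ and regular at $0$, whose sets of poles are non-empty and pairwise disjoint. On the middle ray of the sector, all periods $\int_\gamma\eta_i$ are $O(|t|^{1/2})$; for $i=1$ this is Cauchy's estimate.

On the other hand, on a small disc around a general value of $u$, the polynomial $\Lambda_1$ has a pole in $t$. There $|\chi|\to\infty$, and $\eta_1/\chi=t\,\partial_t\Lambda_1/(2\Lambda_1)$ tends to a non-zero constant. Since $1,\varphi_2,\dots,\varphi_h$ are linearly independent, the $L^2$ norm of $\sum c_i\eta_i$ is at least $\max|c_i|$ for small $t$.

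Therefore the real flat section $\gamma|_V$ of $V^*$ has Hodge norm $O(|t|^{1/2})$. By Schmid's estimates \cite[theorem 6.6]{Sc}, the Hodge norm of a non-zero flat section of a polarized variation over a punctured disc is bounded below, along a ray, by a constant times a power of $\log(1/|t|)$. Hence $\gamma|_V=0$. In particular, $\int_\gamma\eta_1=0$. So $\int_\gamma\chi$ does not depend on $t$ and is zero, as claimed.

\smallskip
{\it Step 5: counting zeros.} By the claim, $\int_0\chi$ is a single-valued odd function on $\Delta_t$. It vanishes at all branch points, and to order three at the moving ones, where $\chi$ has a double zero. Thus
$$
\sigma_t(z)=\varepsilon^{-1}\Bigl(\int_0^{\varepsilon z}\chi\Bigr)^2
$$
is holomorphic for $|z|<\rho$ and has at least $3\nu+1$ zeros in a fixed bounded set, counted with multiplicity. The number $\rho$ is arbitrary. By (\ref{resc}) and Vitali's theorem, $\sigma_t$ converges locally uniformly to an entire function $\sigma$, with
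$$
\sigma'(0)=4a(0)\ne0,\qquad \sigma(z)=O(|z|^{\nu+1})\quad(z\to\infty).
$$
So $\sigma$ is a non-zero polynomial of degree at most $\nu+1$. By Hurwitz's theorem it has at least $3\nu+1$ zeros. This is impossible for $\nu\ge1$.
\end{proof}

\section{Commensurable lengths within an ellipsoid in $\R^d$}

Let us state the equidistribution theorem in the form that we need. Let $K$ be a finitely generated field with a transcendence basis $t_1,\dots,t_n$ over $\Q$. Let $Z$ be a smooth, geometrically irreducible, quasi-projective variety over $K$, and $\xi$ a section of a polarized abelian scheme over $Z$. Extend these data to a smooth family $\mathcal Z\to\mathcal K$, where $\mathcal K$ is a model of $K$, \'etale over the $t$-space. Lift the Haar measure of the torus $|t_1|=\dots=|t_n|=1$ to a measure $d\tau$ on $\mathcal K(\C)$. Almost every point $\tau$ is then an embedding $K\to\C$, with a complex fibre $Z_\tau$.

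{\it Suppose that the Betti map of $\xi$ is an immersion at some point of each $Z_\tau$. Let $z_m\in Z(\bar K)$ be points at which $\xi$ has finite order, only finitely many of them lying in any proper closed subvariety of $Z$. Let $\delta_{m,\tau}$ be the uniform probability measure on the Galois orbit of $z_m$ in $Z_\tau(\C)$. Then, weakly on $\mathcal Z(\C)$,
\begin{equation}\label{equi}
\int\delta_{m,\tau}\,d\tau\ \longrightarrow\ \int\beta_\tau\,d\tau,
\end{equation}
where $\beta_\tau$, the normalized top power of the Betti form, is a probability measure with a smooth density on $Z_\tau(\C)$.}

For $n=0$ this is \cite[theorem 6.2.3]{YZ}; see also K\"uhne \cite{Ku}. For $n>0$ it is \cite[theorem 5.4.6]{YZ}, applied to the pull-back by $\xi$ of the nef N\'eron--Tate adelic line bundle. The base is polarized by the pull-back of the canonically metrized $\mathcal O(1)$ on $\mathbb P^n$, which satisfies the Moriwaki condition. The assumption on the Betti map makes the degree on $Z$ positive \cite[lemma 5.4.4]{YZ}. The points $z_m$ have height zero, so they form a small sequence by nefness and the fundamental inequality \cite[section 5.3]{YZ}.

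\medskip

Now take two spaces $S=S_T$ and $\tilde S=S_{\tilde T}$. Objects related to the second one are marked by a tilde. Let $\Sigma\subset S\times\tilde S$ be the set of torsion points at which $\mu\ne0$ and $\tilde\mu/\mu$ is a non-zero rational number.

\begin{proposition}\label{ratio}
Let $Z\subset S\times\tilde S$ be an irreducible subvariety in which $\Sigma\cap Z$ is Zariski dense. Then $\tilde\mu=r\mu$ on $Z$, with a constant $r\ne0$, and both projections of $Z$ are generically finite onto their images.
\end{proposition}

\begin{proof}
We may assume $\dim Z>0$. By lemma \ref{imm}(b), the algebraic sets $N\xi=0$ are finite. So torsion points are algebraic over $\Q(T,\tilde T)$, and $Z$ is defined over a finite extension $K$ of this field. As there are only countably many subvarieties over $K$, we can choose a sequence $z_m\in\Sigma$ in the smooth part of $Z$ to which (\ref{equi}) applies.

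Let $r_m\in\Q$ be the value of $\tilde\mu/\mu$ at $z_m$. By lemma \ref{gal}, $\tilde\mu=r_m\mu$ on the support of every $\delta_{m,\tau}$. Write this relation as $c_m\mu+\tilde c_m\tilde\mu=0$ with a real unit vector $(c_m,\tilde c_m)$. Passing to a subsequence, we may assume that these vectors converge to $(c,\tilde c)$. The functions $\mu$, $\tilde\mu$ are continuous on $\mathcal Z(\C)$, for a model on which the branch points of each curve remain distinct. Test (\ref{equi}) on $|c\mu+\tilde c\tilde\mu|$ multiplied by a continuous function with compact support. We find that $c\mu+\tilde c\tilde\mu$ vanishes almost everywhere for the limit measure.

Thus, for some embedding $\tau$, this real-analytic function vanishes on a set of positive volume in the irreducible variety $Z_\tau$. Hence it vanishes on all of $Z_\tau$. Evaluating at a conjugate of $z_1$, we see that the relation is $\tilde\mu=r\mu$ with $r=r_1$. Extend $\tau$ to an automorphism of $\C$. By lemma \ref{gal}, the same relation holds at all torsion points of $Z$. By lemma \ref{lin} and continuity, it holds on $Z$.

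Suppose that the fibres of $Z\to S$ have positive dimension. Choose a torsion point $(s,\tilde s)\in Z$ with $\mu(s)\ne0$, at which the Betti map is a local diffeomorphism as in lemma \ref{lin}. Near this point, the fibre over $s$ is given by fixing the first component of the Betti map. It thus corresponds to a rational affine subspace, and torsion points are dense in it. A component of this fibre is then a subvariety of $\tilde S$ of positive dimension, with Zariski dense torsion points, on which $\tilde\mu=r\mu(s)\ne0$. This contradicts proposition \ref{nonconst}. The second projection is treated in the same way.
\end{proof}

\begin{theorem}
For every ellipsoid $\E\subset\R^d$ with distinct semi-axes there is a constant $C$ such that, for all $L>0$:

{\rm(a)} the closed trajectories with lengths commensurable with $L$ have at most $C$ different types;

{\rm(b)} the multiplicity of $L$ in the length spectrum is at most $C$.
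\end{theorem}

\begin{proof}
We show that, for every subset $\Sigma_1\subset\Sigma$, the fibres of $\Sigma_1\to S$ have bounded cardinality. We use induction on the dimension of the Zariski closure of $\Sigma_1$. Proposition \ref{ratio} applies to each component of this closure. So each component has a dense Zariski open subset on which the projection has finite fibres of bounded cardinality. The remaining points of $\Sigma_1$ have a closure of smaller dimension, which completes the induction.

By lemma \ref{gal}, the types of two closed trajectories with commensurable lengths give a point of $\Sigma$, for one of finitely many pairs $T,\tilde T$. This proves (a).

The type determines $\Omega$ and $\mu=(L/N)^2$. Together with $L$, it determines $N$, and hence the polynomial $p$. Now (b) follows from (a) and lemma \ref{comp}.
\end{proof}

We turn to the case when $Z$ has the largest possible dimension, where it can be found explicitly.

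\begin{theorem}
Let $\E$ and $\tilde\E$ be ellipsoids in $\R^d$, each with distinct semi-axes. There is a non-zero polynomial $\Phi(\alpha_1,\dots,\alpha_{d-1})$ with the following property. Suppose that the caustics of a closed trajectory within $\E$ satisfy $\Phi\ne0$, and that its length is commensurable with the length of a closed trajectory within $\tilde\E$. Then a similarity with rational ratio takes $\E$ to $\tilde\E$, and the caustics of the first trajectory to those of the second. In particular, for $\tilde\E=\E$ the two trajectories have the same caustics.
\end{theorem}

\begin{proof}
Take $T=\{0,e_1,\dots,e_d\}$ and $g=d-1$, and let $\tilde T$ run over the sets given by lemma \ref{gal} for $\tilde\E$. Choose a symmetric $\Phi$ which vanishes at degenerate caustics, and on the projections of all components of the Zariski closures of the sets $\Sigma$ that do not dominate $S$. It remains to examine a component $Z$ which dominates $S$.

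By proposition \ref{ratio}, $\dim Z=g\le\dim\tilde S$. So $\tilde T=\{0,\tilde e_1,\dots,\tilde e_d\}$, and $Z$ dominates $\tilde S$ as well. Near a general point, $Z$ is the graph of a biholomorphic map $s\mapsto\tilde s$.

The variation $V\subset H\oplus\tilde H$ of lemma \ref{lin} has rank $2g$. It projects onto both summands, by lemma \ref{imm}(b) for $S$ and $\tilde S$. Hence it is the graph of an isomorphism of variations $\theta:H\to\tilde H$ over a Zariski open subset of $Z$. Extend $\theta$ to $\hat H$ by $\theta\Omega=\tilde\Omega$. The extension is flat, because the derivatives of $(b,\tilde b)$ lie in $V_\R$. It preserves residues and maps $F$ onto $\tilde F$.

Put $\chi=\prod_j(u-u_j)\,du/y$. By lemma \ref{imm}(a), this is the only section of $F$ with a monic numerator of degree $g$ whose derivatives all lie in $F$. Therefore $\theta\chi=\tilde\chi$. By the same lemma, $\partial_v\partial_w\chi$ lies in $F$ exactly when $v_jw_j=0$ for all $j$. So the differential of $s\mapsto\tilde s$ takes the $g$ coordinate vectors to non-zero vectors with disjoint supports. After renumbering, $\tilde u_j$ depends only on $u_j$.

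Consider the functional $\ell(Q\,du/y)=Q(0)/\sqrt{f'(0)}$ on $F$. By proposition \ref{ratio}, locally $\tilde\ell(\tilde\Omega)=\sqrt r\,\ell(\Omega)$. Apply $\bar\partial_v$ to this equality and use (\ref{span}) for $Y=S$. We get $\tilde\ell\circ\theta=\sqrt r\,\ell$ on $H^{1,0}$, and hence on $F$. Evaluating at $\chi$ and squaring gives
$$
\tilde u_1\cdots\tilde u_g=\mathrm{const}\cdot u_1\cdots u_g.
$$
The variables separate, so $Z$ is given by $\tilde u_j=k_ju_j$ with non-zero constants $k_j$.

The monodromy of $H$ around a hyperplane $u_j=e$ is non-trivial exactly when $e\in T$. Indeed, it is then the square of a Dehn twist along a non-separating cycle. Since $\theta$ is an isomorphism of local systems, $\tilde T=k_jT$. Thus all $k_j$ are equal to $k=\max\tilde T/\max T$. The homothety with ratio $k^{-1/2}$ takes $\E$ to $\tilde\E$ and the caustics to the caustics. Finally, $\tilde\mu=\mu/k$ on $Z$, so this ratio is rational by lemma \ref{gal}.
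\end{proof}

The caustics of closed trajectories are dense among all caustics, since the frequency map is locally injective \cite{DR19}. Theorem 2 thus applies to a dense set of caustics. For $d\ge3$ the exceptional set can be infinite.

\begin{example}
The ellipsoid in $\R^3$ with semi-axes $1$, $2$, $4$ has two similar principal sections. Every closed trajectory in the smaller one, traversed twice, has the length of a closed trajectory in the larger one.
\end{example}

\section{Planar case: $d=2$}

For an ellipse, $\Phi$ is a polynomial in one variable, and the only closed trajectories with degenerate caustics lie on the axes. Theorem 2 takes the following form.

\begin{corollary}
For every non-circular ellipse there is a finite set of caustics such that a closed trajectory with any other caustic has length incommensurable with the lengths of all closed trajectories outside its own Poncelet family.
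\end{corollary}

Exceptions do occur.

\begin{example}
In the ellipse with semi-axes $4$ and $3$, the trajectories along the axes have lengths $16$ and $12$, and the rhombus joining the vertices has length $20$. So the length $240$ has multiplicity at least three.
\end{example}

The next statement uses no marking of lengths by rotation numbers; for the marked problem, see \cite{Fi}.

\begin{corollary}
Two non-circular ellipses which have infinitely many lengths of primitive closed trajectories in common are congruent.
\end{corollary}

\begin{proof}
Each caustic gives one primitive length. So one of the common lengths belongs to a caustic with $\Phi\ne0$. The similarity given by theorem 2 preserves this primitive length, and therefore has ratio one.
\end{proof}

\begin{corollary}
For every non-circular ellipse, all lengths of closed trajectories, except possibly the integer multiples of finitely many of them, belong to the singular support of the Dirichlet wave trace $\mathrm{Tr}\cos(t\sqrt{-\Delta})$.
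\end{corollary}

\begin{proof}
Discard the axes and the exceptional caustics of corollary 1. At most one further caustic gives lengths commensurable with the perimeter; discard it too. Let $L$ be the length of a closed trajectory with one of the remaining caustics. It is isolated in the length spectrum, which accumulates only at multiples of the perimeter. The trajectories of length $L$ fill either one invariant torus, or two tori interchanged by a reflection of the ellipse. These are clean fixed point sets \cite{GM2}. By the trace formula \cite{GM1}, each torus contributes a non-zero leading singularity at $L$. The contributions of symmetric tori are equal, so they cannot cancel.
\end{proof}

\section{Conclusion}

The proofs give no explicit value of the constant in theorem 1 and no explicit polynomial in theorem 2. We do not know whether the constant can be chosen to depend on $d$ alone, or whether, for $d\ge3$, similar principal sections are the only source of infinitely many coincidences. Ellipsoids with equal semi-axes are not covered, since they lead to generalized Jacobians. Neither are closed geodesics on the boundary, whose closing condition is not of the Pell type.

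\begin{thebibliography}{99}

\bibitem{GrH} P. Griffiths, J. Harris, On Cayley's explicit solution to Poncelet's porism, {\it Enseign. Math.} {\bf 24} (1978), 31--40.

\bibitem{DR98} V. Dragovi\'c, M. Radnovi\'c, Conditions of Cayley's type for ellipsoidal billiard, {\it J. Math. Phys.} {\bf 39} (1998), 355--362.

\bibitem{DR04} V. Dragovi\'c, M. Radnovi\'c, Cayley-type conditions for billiards within $k$ quadrics in $\R^d$, {\it J. Phys. A} {\bf 37} (2004), 1269--1276.

\bibitem{DR19} V. Dragovi\'c, M. Radnovi\'c, Periodic ellipsoidal billiard trajectories and extremal polynomials, {\it Comm. Math. Phys.} {\bf 372} (2019), 183--211.

\bibitem{GM1} V. Guillemin, R. Melrose, The Poisson summation formula for manifolds with boundary, {\it Adv. Math.} {\bf 32} (1979), 204--232.

\bibitem{PS} V. Petkov, L. Stoyanov, {\it Geometry of the Generalized Geodesic Flow and Inverse Spectral Problems}, 2nd ed., Wiley, 2017.

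\bibitem{GM2} V. Guillemin, R. Melrose, An inverse spectral result for elliptical regions in $\R^2$, {\it Adv. Math.} {\bf 32} (1979), 128--148.

\bibitem{HZ} H. Hezari, S. Zelditch, $C^\infty$ spectral rigidity of the ellipse, {\it Anal. PDE} {\bf 5} (2012), 1105--1132.

\bibitem{Ko} I. Koval, Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse, arXiv:2111.12171.

\bibitem{GH} Z. Gao, P. Habegger, The relative Manin--Mumford conjecture, arXiv:2303.05045.

\bibitem{YZ} X. Yuan, S.-W. Zhang, {\it Adelic Line Bundles on Quasi-Projective Varieties}, Annals of Mathematics Studies, Princeton University Press, 2026; arXiv:2105.13587.

\bibitem{CZ} P. Corvaja, U. Zannier, Finiteness theorems on elliptical billiards and a variant of the dynamical Mordell--Lang conjecture, {\it Proc. London Math. Soc.} {\bf 127} (2023), 1268--1337.

\bibitem{Hu} V. Huguin, Rational maps with rational multipliers, {\it J. \'Ec. polytech. Math.} {\bf 10} (2023), 591--599.

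\bibitem{MV} J. Moser, A. Veselov, Discrete versions of some classical integrable systems and factorization of matrix polynomials, {\it Comm. Math. Phys.} {\bf 139} (1991), 217--243.

\bibitem{Jo} B. Jovanovi\'c, The Jacobi--Rosochatius problem on an ellipsoid: the Lax representations and billiards, {\it Arch. Ration. Mech. Anal.} {\bf 210} (2013), 101--131.

\bibitem{vM} P. van Moerbeke, The spectrum of Jacobi matrices, {\it Invent. Math.} {\bf 37} (1976), 45--81.

\bibitem{ACZ} Y. Andr\'e, P. Corvaja, U. Zannier, The Betti map associated to a section of an abelian scheme, {\it Invent. Math.} {\bf 222} (2020), 161--202.

\bibitem{BG} A. Bogatyrev, Q. Gendron, The space of solvable Pell--Abel equations, arXiv:2306.00884.

\bibitem{De} P. Deligne, {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Sc} W. Schmid, Variation of Hodge structure: the singularities of the period mapping, {\it Invent. Math.} {\bf 22} (1973), 211--319.

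\bibitem{Ku} L. K\"uhne, Equidistribution in families of abelian varieties and uniformity, arXiv:2101.10272.

\bibitem{Fi} C. Fierobe, Spectral rigidity among ellipses, Bialy's conjecture and local extrema of Mather's beta function, arXiv:2603.09439.

\end{thebibliography}

\end{document}
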